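\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[The minimal degree of $2$-primary torsion]{On the minimal degree of definition of $2$-primary torsion over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if an elliptic curve over a number field of degree $d$ has a rational point of order $2^N$, then $d\cdot 2^{\nu_2(d)}>2^{2N-12}$. Up to the constant, this is best possible. We deduce that on curves without complex multiplication such a point has order $o(d)$. We also deduce that, for fixed $s$ and large $N$, the least degree in which $\Z/2^s\Z\oplus\Z/2^N\Z$ occurs is exactly $\varphi(2^s)\varphi(2^N)$. The main ingredient is a non-vanishing theorem: $L(f,1)\neq 0$ for every newform $f$ of weight $2$, level $2^n$ and primitive character.
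\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, let $E/K$ be an elliptic curve, and suppose that $E(K)$ contains a subgroup $T\cong \Z/2^s\Z\oplus\Z/2^N\Z$, with $0\leq s\leq N$. This article asks how small $d$ can be, and which powers of $2$ must divide it, when no condition is placed on $K$ or on $E$.

For curves that are defined over $\Q$ and have no complex multiplication (CM), both questions were answered by Gonz\'alez-Jim\'enez and Lozano-Robledo \cite{GL}, using the classification of $2$-adic images in \cite{RZB}. They proved, for instance, that a point of order $2^N$ with $N\geq 4$ has degree divisible by $2^{2N-7}$. Their method applies over any fixed base field, with constants that depend on that field. For CM curves, the least degrees were found by Bourdon and Clark \cite{BC1,BC2}.

Much less is known when $E$ is arbitrary. Merel \cite{Merel} showed that $N$ is bounded in terms of $d$ (see \cite{Yap} for a new approach to his theorem). The bound of Parent \cite{Parent} for $2^N$ is exponential in $d$. Hindry and Silverman \cite{HS} obtained the bound $O(d\log d)$ when $j(E)$ is integral. Our first result holds for all curves over all number fields. Here $\nu_2$ denotes the $2$-adic valuation.

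\begin{thm}\label{thm-main1}
Let $K$ be a number field of degree $d$, and let $E/K$ be an elliptic curve with a $K$-rational point of order $2^N$. Then:
\begin{enumerate}
\item $d\cdot 2^{\nu_2(d)}>2^{2N-12}$, and
\item $d^2>2^{2N-12}\cdot[\Q(j(E)):\Q]$.
\end{enumerate}
Moreover, (1) is best possible up to the constant, both when $d$ is odd and when $d$ is a power of $2$: for every $N\geq 3$ there are examples with $d=2^{2N-4}+1$, and examples with $d=2^{N-1}$.
\end{thm}

\begin{cor}\label{cor-main}
With the same notation, $N<6+(\log_2 d+\nu_2(d))/2$. If $d$ is odd, or if $d>2$ and the only subfields of $K$ are $\Q$ and $K$, then $2^N<64\sqrt d$.
\end{cor}

The examples with $d=2^{N-1}$ have CM. Our second result says that only CM curves can produce linear growth.

\begin{thm}\label{thm-main2}
For every $C>0$ there is an integer $N_0(C)$ with the following property. Let $N\geq N_0(C)$, let $K$ be a number field of degree $d\leq C\cdot 2^N$, and let $E/K$ be an elliptic curve such that $E(K)$ contains $\Z/2^s\Z\oplus\Z/2^N\Z$, with $0\leq s\leq N$. Then $E$ has CM by an order $R$ of an imaginary quadratic field $F\subseteq K$ in which $2$ splits, and $d$ is divisible by $h(R)\varphi(2^s)\varphi(2^N)$.

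In particular, a rational point of $2$-power order on a non-CM elliptic curve over a number field of degree $d$ has order $o(d)$ as $d\to\infty$, uniformly in the field and the curve.
\end{thm}

Here $h(R)$ is the class number and $\varphi$ is Euler's function. As a consequence we obtain the exact minimal degree.

\begin{cor}\label{cor-exact}
Fix $s\geq 0$. For all large $N$, the least degree of a number field $K$ such that $\Z/2^s\Z\oplus\Z/2^N\Z\subseteq E(K)$ for some $E/K$ is $\varphi(2^s)\varphi(2^N)$. Every curve that attains it has $j(E)=-15^3$ or $255^3$. In particular, the least degree of a non-cuspidal point on $X_1(2^N)$ is $2^{N-1}$ for all large $N$.
\end{cor}

For torsion of prime order, Derickx and Stoll \cite{DS} have shown that sharp bounds would follow from conjectures on the scarcity of newforms of unexpectedly high rank. They call a newform \emph{strange} if its character is non-trivial and its central $L$-value is zero, and they exhibit strange newforms at many prime levels. The results above rest on the following theorem, which has no exceptional set.

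\begin{thm}\label{thm-main3}
Let $f$ be a newform of weight $2$ and level $2^n$ whose character has conductor $2^n$. Then $L(f,1)\neq 0$.
\end{thm}

The proof is $2$-adic. The slopes of these newforms at $2$ are distinct and lie between $0$ and $1$. We show that the modular symbol of a form of slope $\alpha\leq 1/2$ is congruent to one of slope $2\alpha$ and half the level. The Atkin--Lehner involution exchanges the slopes $\alpha$ and $1-\alpha$. These two moves reduce every form to one of two elementary cases, and they preserve an inequality that implies $L(f,1)\neq 0$.

Several ideas are borrowed. The estimate for the Hecke operator in the Mahler basis follows the method of Liu, Wan and Xiao \cite{LWX}. The reflection of slopes is used there, and by Bergdall and Pollack \cite{BP}, to study the slopes themselves. Modular symbols on a subset of the cusps appear in \cite{BD}. The passage from rank zero to points of low degree is due to Derickx, Kamienny, Stein and Stoll \cite{DKSS,DS}.

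\begin{remark}
Our results have three limitations. First, we only treat the prime $2$: for an odd prime $p$, the two moves do not reach the slopes between $1/p$ and $1-1/p$. Second, the proof gives no value for $N_0(C)$, because it uses Theorem \ref{thm-ct}. Third, non-CM torsion is expected to be $O(d^{1/2+\varepsilon})$ in all degrees (see \cite{Bourdon}). For points of $2$-power order, Theorem \ref{thm-main1} proves this when $\nu_2(d)$ is bounded, but in general we only obtain $o(d)$.
\end{remark}

Section \ref{sec-prior} collects the results that we quote. In Section \ref{sec-proofs} we first prove Theorem \ref{thm-main3}, and then deduce the other statements. Section \ref{sec-examples} contains the examples that show sharpness, and a calculation at level $16$.

\section{Prior Results in the Literature}\label{sec-prior}

We fix an isomorphism $\C\cong\overline{\Q}_2$. In the first two results, $n\geq 4$ and $\chi$ is an even primitive Dirichlet character modulo $2^n$. We write $a_m(f)$ for the Fourier coefficients of $f$, and $\overline f$ for the form with the complex conjugate coefficients.

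\begin{thm}[Atkin, Lehner, Li; \cite{Miyake}, \S 4.6]\label{thm-al}
The space $S_2(2^n,\chi)$ has a basis of newforms. Each newform $f$ satisfies $a_2(f)\,a_2(\overline f)=2$, and its transform under $w:z\mapsto -1/(2^nz)$ is a non-zero multiple of the newform $\overline f\in S_2(2^n,\overline\chi)$.
\end{thm}

\begin{thm}[Buzzard, Kilford, \cite{BK}, Theorem B]\label{thm-bk}
Let $e=2^{n-3}$, and let $v$ be the valuation of $\overline{\Q}_2$ with $v(2)=e$. There are $e-1$ newforms $f$ in $S_2(2^n,\chi)$, and the numbers $v(a_2(f))$ are $1,2,\ldots,e-1$.
\end{thm}

The theorem in \cite{BK} says that the eigenvalues of $U_2$ on overconvergent forms of this weight and character have valuations $0,1,2,\ldots$, each occurring once. The statement above follows, because $M_2(2^n,\chi)$ has dimension $e+1$, its eigenvalues have valuation at most $e$, and the two Eisenstein series have eigenvalues $1$ and $2$.

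The next two results concern Mordell--Weil groups and gonality.

\begin{thm}[Kato, \cite{Kato}, Corollary 14.3]\label{thm-kato}
Let $A/\Q$ be an isogeny factor of $J_1(M)$. If $L(A,1)\neq 0$, then $A(\Q)$ is finite.
\end{thm}

\begin{thm}[Abramovich, \cite{Abr}]\label{thm-abr}
Let $\Gamma\subseteq\operatorname{PSL}(2,\Z)$ be a congruence subgroup. Every non-constant rational function on the complex modular curve $X_\Gamma$ has degree at least $\frac{7}{800}[\operatorname{PSL}(2,\Z):\Gamma]$.
\end{thm}

For $X_1(2^n)$ with $n\geq 2$, the index is $3\cdot 2^{2n-3}$. The last two results describe Galois images. They are not needed for the bounds of Theorem \ref{thm-main1}.

\begin{thm}[Serre, \cite{Serre}; Cadoret, Tamagawa, \cite{CT}, Theorem 1.1]\label{thm-ct}
For every $D\geq 1$ there is a number $B(D)$ such that, for every non-CM elliptic curve over a number field of degree at most $D$, the image of the $2$-adic Galois representation has index at most $B(D)$ in $\GL(2,\Z_2)$.
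\end{thm}

\begin{thm}[Stevenhagen, \cite{Stev}; Bourdon, Clark, \cite{BC1}]\label{thm-cm}
Let $E$ be an elliptic curve with CM by an order $R$ of $F$, and let $M\geq 1$. The action of Galois on the $M$-torsion of a model of $E$ over $F(j(E))$ induces a homomorphism
$$\Gal(\overline\Q/F(j(E)))\to (R/MR)^\times/R^\times$$
which is surjective, and which is unchanged by twisting.
\end{thm}

\section{Proofs}\label{sec-proofs}

\subsection{Modular symbols as functions on $\Z_2$}

Let $\Lambda=\Z_2[[t]]$ and $\m=(2,t)$, with the convention $\m^r=\Lambda$ for $r\leq 0$. Let $\kappa:\Z_2^\times\to\Lambda^\times$ be the continuous character with $\kappa(-1)=1$ and $\kappa(5)=1+t$. On continuous functions $\phi:\Z_2\to\Lambda$ we define two operators:
\begin{align}
\label{eq-U}
\begin{split}
(U\phi)(z)&=\phi(2z)-\kappa(3+8z)\,\phi\Big(-\frac{1+2z}{3+8z}\Big)\\
&\quad+\kappa(1-4z)\,\phi\Big(\frac{2z}{1-4z}\Big)-\kappa(1+4z)\,\phi\Big(-\frac{1+2z}{1+4z}\Big),
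\end{split}\\
\label{eq-iota}
(\iota\phi)(z)&=\kappa(1+4z)\,\phi\Big(-\frac{z}{1+4z}\Big).
\end{align}

Let $n\geq 4$, and let $\chi$ be an even primitive character modulo $2^n$, so that $\chi(5)$ has order $2^{n-2}$. Put
$$e=2^{n-3},\qquad \pi=\chi(5)-1,\qquad \OO=\Z_2[\pi],\qquad L=\OO[1/2].$$
We normalize the valuation of $\overline\Q_2$ by $v(\pi)=1$, so $v(2)=e$. For a function $\phi$, we write $v(\phi)$ for the least valuation of a value of $\phi$. The substitution $t\mapsto\pi$ turns $\kappa$ into $\chi$. Formulas \eqref{eq-U} and \eqref{eq-iota} then define operators on continuous functions $\Z_2\to L$. They preserve the subspace $W$ of functions of period $2^{n-2}$.

Let $\mathcal C\subset\mathbb P^1(\Q)$ be the set of cusps with even denominator, including $\infty$. By a \emph{symbol} we mean a map $\xi:\mathcal C\times\mathcal C\to\overline\Q_2$ such that
$$\xi(a,b)+\xi(b,c)=\xi(a,c),\qquad \xi(\gamma a,\gamma b)=\chi(r)\xi(a,b)\ \text{ for } \gamma=\mat{*}{*}{*}{r}\in\Gamma_0(2^n).$$
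For a symbol $\xi$ and $z\in\Z$, we put
\begin{gather*}
(U\xi)(a,b)=\xi\Big(\frac a2,\frac b2\Big)+\xi\Big(\frac{a+1}2,\frac{b+1}2\Big),\qquad (\iota\xi)(a,b)=\xi(-a,-b),\\
\phi_\xi(z)=\xi\Big(\frac1{4z+2},\frac1{4z}\Big).
\end{gather*}
The operators $U$ and $\iota$ commute on symbols, and $\iota^2=1$.

\begin{lemma}\label{lem-symbols}
The function $\phi_\xi$ has period $2^{n-2}$, and so extends to $\Z_2$. We have $\phi_{U\xi}=U\phi_\xi$, $\phi_{\iota\xi}=\iota\phi_\xi$ and $v(\phi_\xi)=v(\xi)$. In particular, $\xi\mapsto\phi_\xi$ is injective.
\end{lemma}

\begin{proof}
Write $\{a,b\}$ for the divisor $(b)-(a)$, and view $\xi$ as an additive function of such divisors. Let $\Delta=\{1/2,\infty\}$ and $\gamma_z=\mat{1}{0}{4z}{1}$, so that $\phi_\xi(z)=\xi(\gamma_z\Delta)$. If $\gamma\in\Gamma_0(4)$ has bottom row $(c,r)$ and $4z\equiv c/r \bmod 2^n$, then $\gamma\gamma_z^{-1}$ has bottom row congruent to $(0,r)$. This proves the periodicity, and also
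\begin{equation}\label{eq-row}
\xi(\gamma\Delta)=\chi(r)\,\phi_\xi\Big(\frac{c}{4r}\Big).
\end{equation}

The group $\Gamma_0(4)$ is generated by $-1$, by $\alpha=\mat1101$, which fixes $\infty$, and by $\sigma=\mat{-1}{1}{-4}{3}$, which fixes $1/2$. The set $\mathcal C$ is the union of the orbits of these two cusps. Hence every $\{a,b\}$ with $a,b\in\mathcal C$ is an integral combination of divisors $\gamma\Delta$, and \eqref{eq-row} gives $v(\xi)=v(\phi_\xi)$.

Let $\beta_0=\mat1002$ and $\beta_1=\mat1102$. Then
$$\beta_0\gamma_z=\mat{1}{0}{8z}{1}\beta_0,\qquad \beta_1\gamma_z=\mat{1+4z}{-2z}{8z}{1-4z}\beta_1,$$
while $\beta_0\Delta=\{1/4,\infty\}=\Delta-\sigma\Delta$ and $\beta_1\Delta=\{3/4,\infty\}=\Delta-\sigma^{-1}\Delta$. Thus $\phi_{U\xi}(z)$ is the alternating sum of four values $\xi(\gamma\Delta)$, whose matrices have bottom rows
$$(8z,\,1),\quad(-8z-4,\,8z+3),\quad(8z,\,1-4z),\quad(8z+4,\,-4z-1).$$
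By \eqref{eq-row}, this is \eqref{eq-U}. Finally, $\phi_{\iota\xi}(z)=\xi(\gamma_{-z}\alpha^{-1}\Delta)$, and $\gamma_{-z}\alpha^{-1}$ has bottom row $(-4z,1+4z)$. This gives \eqref{eq-iota}.
\end{proof}

For $1\leq j<e$, let $f_j\in S_2(2^n,\chi)$ be the newform with $v(a_2(f_j))=j$ given by Theorem \ref{thm-bk}, and put $\lambda_j=a_2(f_j)$. By uniqueness, $f_j$ is fixed by $\Gal(\overline\Q_2/L)$, so $\lambda_j\in\OO$. Put also $\lambda_e=2$. Thus $v(\lambda_j)=j$ for $1\leq j\leq e$. Let $V_j\subseteq W$ be the $\lambda_j$-eigenspace of $U$, and let $\delta\in W$ be the characteristic function of $2^{n-2}\Z_2$.

\begin{lemma}\label{lem-two}
For $1\leq j\leq e$, the space $V_j\otimes_L\overline\Q_2$ contains two linearly independent functions of the form $\phi_\xi$. Moreover, $\delta\in V_e$ and $\iota\delta=\delta$.
\end{lemma}

\begin{proof}
If $f\in M_2(2^n,\chi)$ vanishes at all cusps in $\mathcal C$, then $\xi_f(a,b)=\int_a^b f(z)\,dz$ is a symbol, and $U\xi_f=\xi_{U_2f}$. For $j<e$ we take $\xi_{f_j}$ and $\iota\xi_{f_j}$. They are independent, because on closed paths of $X_1(2^n)$ they give a holomorphic and an anti-holomorphic cohomology class.

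The equalities $U\delta=2\delta$ and $\iota\delta=\delta$ follow from \eqref{eq-U} and \eqref{eq-iota}, since $\chi(1-2^{n-1})=-1$. Define $h$ on $\mathcal C$ by $h(\gamma\infty)=\chi(r)$ for $\gamma=\mat{*}{*}{*}{r}\in\Gamma_0(2^n)$, and $h=0$ elsewhere. Then $\delta=\phi_\xi$ for the symbol $\xi(a,b)=h(b)-h(a)$.

The Eisenstein series $G=\sum_{m\geq1}\sum_{k\mid m}\chi(m/k)\,k\,q^m$ satisfies $U_2G=2G$. It vanishes at the cusps in $\mathcal C$, and not at $0$. If $\gamma=\mat{1}{0}{2^n}{1}$, which generates the stabilizer of $0$ up to sign, it follows that $\xi_G(\infty,\gamma\infty)\neq0$. As $\xi(\infty,\gamma\infty)=0$, the symbols $\xi$ and $\xi_G$ are independent.
\end{proof}

\subsection{An estimate in the Mahler basis}

Define $U_{m,k}$ and $\iota_{m,k}$ in $\Lambda$ by
$$U\binom zk=\sum_{m\geq0}U_{m,k}\binom zm,\qquad \iota\binom zk=\sum_{m\geq0}\iota_{m,k}\binom zm.$$

\begin{lemma}\label{lem-mahler}
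For all $m,k\geq0$ we have $U_{m,k}\in\m^{\,m+1-\lceil k/2\rceil}$ and $\iota_{m,k}\in\m^{\,m-k}$. For $m\geq1$ we have $\iota_{m,m-1}\equiv mt\bmod\m^2$.
\end{lemma}

\begin{proof}
We apply the operators to the generating function $(1+y)^z=\sum_k\binom zk y^k$. Let $I$ be either of the ideals $(2,t,y^2)$ and $(2,t,y)$ of $\Lambda[[y]]$. Let $\mathcal F$ be the set of continuous functions $\Z_2\to\Lambda[[y]]$ whose $m$-th Mahler coefficient lies in $I^m$ for all $m$. Define $\mathcal F^+$ in the same way with $I^{m+1}$. The product $\binom za\binom zb$ is an integral combination of the $\binom zc$ with $c\leq a+b$. Hence $\mathcal F$ is a ring, and $\mathcal F^+$ is a closed ideal that contains the constants in $I$. In this proof, congruences between functions are modulo $\mathcal F^+$.

Call a function \emph{small} if it has the form $\sum_{i\geq0}2^ip_i(z)$, where $p_i$ is a polynomial of degree at most $i$ that maps $\Z_2$ to $\Z_2$. For $b\in1+I$ we have $b^z\in\mathcal F$, and
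\begin{equation}\label{eq-small}
b^{\epsilon(z)}\equiv1\quad\text{if $\epsilon$ is small.}
\end{equation}
Indeed, $b^{2^i}=1+x$ with $x\in I^{i+1}$, and $(1+x)^{p_i(z)}=\sum_r\binom{p_i(z)}{r}x^r$, where $\binom{p_i(z)}r$ has degree at most $ir$ and $x^r\in I^{ir+r}$.

For $a\in1+4\Z_2$ we have $\kappa(a)=(1+t)^{\ell(a)}$, with $\ell(a)=\log a/\log5$. The coefficient of $z^i$ in $\ell(1\pm4z)$ has $2$-adic valuation $2i-2-\nu_2(i)$. This is $0$ for $i=1$, it is $1$ for $i=2$, and it is at least $i$ for $i\geq3$. Since $2z^2=4\binom z2+2z$, the functions $\ell(1\pm4z)-z$ are small. The function $\ell(1+8z/3)$ is small too, as $3i-2-\nu_2(i)\geq i$ for $i\geq 1$. Since $\kappa(3)\in1+I$, we obtain
$$\kappa(1\pm4z)\equiv(1+t)^z,\qquad \kappa(3+8z)\equiv1.$$

Now take $I=(2,t,y^2)$. The four arguments of $\phi$ in \eqref{eq-U} are
$$2z,\qquad-\frac13+\frac{2z}{9+24z},\qquad\frac{2z}{1-4z},\qquad-1+\frac{2z}{1+4z}.$$
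Each of them is its value at $0$, plus $2z$, plus twice a small function. By \eqref{eq-small} with $b=(1+y)^2$,
$$U(1+y)^z\equiv(1+y)^{2z}\Big(1-(1+y)^{-1/3}+(1+t)^z\big(1-(1+y)^{-1}\big)\Big).$$
The right-hand side lies in $y\mathcal F$. Therefore $\sum_kU_{m,k}y^k\in yI^m+I^{m+1}$. The coefficient of $y^k$ in an element of $I^r$ lies in $\m^{\,r-\lfloor k/2\rfloor}$. As $\lfloor (k-1)/2\rfloor=\lceil k/2\rceil-1$, the bound for $U_{m,k}$ follows.

Finally, take $I=(2,t,y)$. The function $-z/(1+4z)-z$ is small, so $\iota(1+y)^z\equiv(1+t)^z(1+y)^z$. Hence $\sum_k\iota_{m,k}y^k$ lies in $(t+y)^m+I^{m+1}$. This gives both statements about $\iota$.
\end{proof}

\subsection{Congruences between consecutive levels}

We give $\phi\in W$ the coordinates $u=(u_m)_{m\geq0}$ defined by
$$\phi(z)=\sum_{m\geq0}u_m\,\pi^{\lceil m/2\rceil}\binom zm.$$
The space $W$ is spanned by the functions $\zeta^z$ with $\zeta^{2^{n-2}}=1$, whose Mahler coefficients $(\zeta-1)^m$ have valuation at least $m$. Thus $u_m\to0$. We group the coordinates into blocks $u^{[i]}=(u_{2i-2},u_{2i-1})$, for $i\geq1$.

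Let $A$ be the matrix with entries
$$A_{m,k}=U_{m,k}(\pi)/\pi^{\,m+1-\lceil k/2\rceil}.$$
These lie in $\OO$ by Lemma \ref{lem-mahler}. Since $m+1-\lceil m/2\rceil=\lfloor m/2\rfloor+1$, the $i$-th block of $U\phi$ is $\pi^i(Au)^{[i]}$. Write $\lambda_j=\pi^j\mu$, with $\mu\in\OO^\times$. Then $\phi\in V_j$ if and only if
\begin{equation}\label{eq-eigen}
(Au)^{[i]}=\pi^{j-i}\mu\,u^{[i]}\ \text{ for } i\leq j,\qquad u^{[i]}=\pi^{i-j}\mu^{-1}(Au)^{[i]}\ \text{ for } i>j.
\end{equation}
Let $A_j$ be the upper left $2j\times2j$ submatrix of $A$.

\begin{lemma}\label{lem-basis}
Let $1\leq j\leq e$. Then $A_j$ is invertible over $\OO$, and the map $V_j\to L^2$, $\phi\mapsto u^{[j]}$, is an isomorphism. If $\phi\in V_j$ and $u^{[j]}$ is integral, then $u$ is integral and $u^{[i]}\equiv0\bmod\pi$ for all $i>j$.
\end{lemma}

\begin{proof}
By induction we may assume that $A_{j-1}$ is invertible; for $j=1$ this says nothing. Let $\phi\in V_j$ be non-zero, and scale it so that $u$ is integral and non-zero modulo $\pi$. By \eqref{eq-eigen}, modulo $\pi$ we have $u^{[i]}\equiv0$ for $i>j$, and $(Au)^{[i]}\equiv0$ for $i<j$. If also $u^{[j]}\equiv0$, then the invertibility of $A_{j-1}$ gives $u\equiv0$, a contradiction. This proves the last statement, and shows that the map to $L^2$ is injective. It is surjective by Lemma \ref{lem-two}.

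As $u^{[j]}$ ranges over $\OO^2$, equations \eqref{eq-eigen} now show that the image of $A_j$ modulo $\pi$ contains every vector supported on block $j$. That image also surjects onto the first $j-1$ blocks, because $A_{j-1}$ is invertible. Hence $A_j$ is invertible.
\end{proof}

Let $\phi_j\in V_j$ be the function with $u^{[j]}=(1,0)$, and put $\psi_j=\phi_j+\iota\phi_j$. Both take values in $\OO$, and $\psi_j(0)=2\phi_j(0)$.

\begin{lemma}\label{lem-plus}
The $\iota$-invariant subspace of $V_j$ is the line spanned by $\psi_j$, and $v(\psi_j)\leq j$.
\end{lemma}

\begin{proof}
The Mahler coefficient of index $2j-1$ of $\phi_j$ is zero. That of $\iota\phi_j$ is
$$\sum_{k\geq0}\iota_{2j-1,k}(\pi)\,\pi^{\lceil k/2\rceil}u_k.$$
By Lemma \ref{lem-mahler}, the term $k=2j-2$ has valuation exactly $j$, and a term with $k<2j-2$ has valuation at least $2j-1-\lfloor k/2\rfloor\geq j+1$. The term $k=2j-1$ is zero. The terms with $k\geq2j$ have valuation at least $j+1$, by Lemma \ref{lem-basis}. So the sum has valuation $j$. It follows that $v(\psi_j)\leq j$, and that $\iota\phi_j\neq\pm\phi_j$.

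By Lemmas \ref{lem-two} and \ref{lem-basis}, the plane $V_j\otimes\overline\Q_2$ consists of functions that come from symbols. Hence $\iota$ is an involution of $V_j$. It is not $\pm1$, so its invariants form a line.
\end{proof}

Let $\chi'$ be any even primitive character modulo $2^{n+1}$. We mark the objects attached to $\chi'$ with a prime. Sending $t$ to $\pi$ and to $\pi'$, we identify
$$\OO/\pi^{e-1}\OO\;=\;\F_2[t]/(t^{e-1})\;=\;\OO'/\pi'^{\,e-1}\OO',$$
and we call this ring $\Omega$.

\begin{lemma}\label{lem-cong}
For $1\leq j\leq e$, the functions $\phi_j$ and $\phi'_j$ have the same reduction $\Z_2\to\Omega$. The same is true of $\psi_j$ and $\psi'_j$.
\end{lemma}

\begin{proof}
Let $r=m+1-\lceil k/2\rceil$. If $r\leq0$, then $A_{m,k}$ is the value at $\pi$ of $t^{-r}U_{m,k}\in\Lambda$. If $r>0$, write $U_{m,k}=\sum_{i=0}^r2^it^{r-i}x_i$ with $x_i\in\Lambda$. As $v(2/\pi)=e-1$, we get $A_{m,k}\equiv x_0(\pi)\bmod\pi^{e-1}$. The same holds for $\chi'$. Therefore $A$ and $A'$ have the same image over $\Omega$.

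Let $u,u'$ be the images over $\Omega$ of the coordinates of $\phi_j,\phi_j'$. They have finite support, they agree on block $j$, and they satisfy \eqref{eq-eigen} with units $\mu=(Au)_{2j-2}$ and $\mu'=(Au')_{2j-2}$. Suppose that $u\equiv u'\bmod t^c$, where $0\leq c<e-1$. Then $\mu\equiv\mu'\bmod t^c$. By \eqref{eq-eigen}, modulo $t^{c+1}$ we have $(u-u')^{[i]}\equiv0$ for $i>j$, and $(A(u-u'))^{[i]}\equiv0$ for $i<j$. Since $A_{j-1}$ is invertible, $u\equiv u'\bmod t^{c+1}$. By induction $u=u'$, which is the first claim. The second follows, because $\iota$ is defined over $\Lambda$.
\end{proof}

\subsection{Non-vanishing}

\begin{prop}\label{prop-key}
For every $n\geq4$, every even primitive $\chi$ modulo $2^n$, and every $1\leq j\leq e$, we have
\begin{equation}\label{eq-key}
v(\phi_j(0))<v(\psi_j).
\end{equation}
\end{prop}

\begin{proof}
Let $\psi$ be any non-zero $\iota$-invariant element of $V_j\otimes\overline\Q_2$. By Lemma \ref{lem-plus} and the equality $\psi_j(0)=2\phi_j(0)$, inequality \eqref{eq-key} is equivalent to
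\begin{equation}\label{eq-key2}
v(\psi(0))<e+v(\psi).
\end{equation}
We prove four statements.

\begin{enumerate}[(i)]
\item \emph{The inequality holds for $j=1$.} Indeed, $\phi_1\equiv1\bmod\pi$ by Lemma \ref{lem-basis}, so $\psi_1\equiv2\equiv0\bmod\pi$.

\item \emph{The inequality holds for $j=e$, and $\phi_e(0)$ is a unit.} The function $\psi=\delta$ satisfies \eqref{eq-key2}. Moreover, $\psi_e=2\phi_e(0)\delta$ and $v(\psi_e)\leq e$, so $v(\phi_e(0))=0$.

\item \emph{If it holds for $(\chi,j)$, then it holds for $(\chi',j)$, for every even primitive $\chi'$ modulo $2^{n+1}$.} Let $c=v(\phi_j(0))$. If $j<e$, then $c<v(\psi_j)\leq j\leq e-1$. If $j=e$, then $c=0$. In both cases $c\leq e-2$. So the image of $\phi_j(0)$ in $\Omega$ is non-zero and exactly divisible by $t^c$, while all values of $\psi_j$ are divisible by $t^{c+1}$. By Lemma \ref{lem-cong}, $v'(\phi'_j(0))=c$ and $v'(\psi'_j)\geq c+1$.

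\item \emph{For $j<e$, it holds for $(\chi,j)$ if and only if it holds for $(\overline\chi,e-j)$.} For all cusps $a,b\in\mathbb P^1(\Q)$, put
$$\xi(a,b)=\int_a^bf_j(z)\,dz+\int_{-a}^{-b}f_j(z)\,dz.$$
The restriction of $\xi$ to $\mathcal C\times\mathcal C$ is a non-zero $\iota$-invariant symbol with eigenvalue $\lambda_j$, so we may take $\psi=\phi_\xi$. The relation $U\xi=\lambda_j\xi$ holds for all pairs of cusps. At $(0,\infty)$ it gives
$$\psi(0)=\xi(1/2,\infty)=(\lambda_j-1)\,\xi(0,\infty),$$
and $\lambda_j-1$ is a unit. A cusp outside $\mathcal C$ has the form $\gamma0$ with $\gamma\in\Gamma_0(2^n)$. Then $\gamma\infty\in\mathcal C$, and $\xi(\gamma0,\gamma\infty)$ has the same valuation as $\psi(0)$. Together with Lemma \ref{lem-symbols}, this shows that $v(\psi)$ is the least valuation of $\xi$ on all pairs of cusps. Hence \eqref{eq-key2} is equivalent to
\begin{equation}\label{eq-key3}
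v(\xi(0,\infty))<e+\min\{v(\xi(a,b)):a,b\in\mathbb P^1(\Q)\}.
\end{equation}
The map $w$ exchanges $0$ and $\infty$, so \eqref{eq-key3} is unchanged if $\xi(a,b)$ is replaced by a non-zero multiple of $\xi(wa,wb)$. By Theorem \ref{thm-al}, and because $w(-a)=-wa$, the function attached to $\overline{f_j}$ is such a multiple. The form $\overline{f_j}$ has character $\overline\chi$, and $v(a_2(\overline{f_j}))=e-j$.
\end{enumerate}

We conclude by induction on $n$. For $n=4$ we have $e=2$, so (i) and (ii) suffice. Assume the result for $n$. At level $2^{n+1}$ the index $j$ runs from $1$ to $2e$. Statement (iii) covers $j\leq e$ for all characters. Then (iv) covers $e<j<2e$, and (ii) covers $j=2e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main3}]
There are no such newforms for $n\leq3$. For $n\geq4$ we have $f=f_j$ for some $j<e$. By \eqref{eq-key3}, the number $\xi(0,\infty)=2\int_0^{i\infty}f(z)\,dz$ is not zero. It is a non-zero constant times $L(f,1)$.
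\end{proof}

\subsection{Points of low degree}

We view a non-cuspidal point of $X_1(2^n)$ as a pair $x=(E,P)$, and write $\langle a\rangle x=(E,aP)$. The argument for the next result is that of \cite[\S7]{DKSS} and \cite[\S\S2,4]{DS}. The new input is Theorem \ref{thm-main3}.

\begin{thm}\label{thm-step}
Let $x=(E,P)$ be a non-cuspidal point of $X_1(2^n)$ of degree $d\leq2^{2n-12}$. Then $\Q(x)$ has an automorphism of order $2$ that is trivial on the field of definition of the point $(E,2P)\in X_1(2^{n-1})$.
\end{thm}

\begin{proof}
The hypothesis forces $n\geq6$. Let $\tau=\langle1+2^{n-1}\rangle$ and $J=J_1(2^n)$. A character modulo $2^n$ is primitive exactly when it sends $1+2^{n-1}$ to $-1$. So the $L$-function of $(1-\tau)J$ is the product of the $L(f,s)$ over the newforms of Theorem \ref{thm-main3}. By Theorem \ref{thm-kato}, this abelian variety has finitely many rational points.

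Let $D$ be the sum of the conjugates of $x$, and let $Z=\tau D-D$. Since $2Z=(1-\tau)Z$, the class of $Z$ is a rational torsion point of $J$. Such points inject into $J(\F_3)$, which is killed by $T_3-1-3\langle3\rangle$ by the Eichler--Shimura relation. Here $T_3(E,P)$ is the sum of the images of $(E,P)$ under the four isogenies of degree $3$. Thus $(T_3-1-3\langle3\rangle)Z$ is a principal divisor. Its positive part has degree at most
$$8d\leq2^{2n-9}<\tfrac7{800}\cdot3\cdot2^{2n-3}.$$
By Theorem \ref{thm-abr} it is zero, that is, $T_3Z=Z+3\langle3\rangle Z$ as divisors.

Suppose that $Z\neq0$. Fix a curve that occurs in $Z$, and consider the curves related to it by isogenies of $3$-power degree. On this set define $\rho$ to be the distance from the fixed curve in the isogeny tree if there is no CM, and the $3$-adic valuation of the conductor of the endomorphism ring otherwise. Every curve has a $3$-isogeny that raises $\rho$ by one. If $\rho>0$, then three of its four $3$-isogenies do so.

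Choose a point $x_1$ of $Z$ in this set with $\rho$ maximal, and a point $x_2$ of $T_3x_1$ with $\rho(x_2)=\rho(x_1)+1$. The coefficient of $x_2$ in $T_3Z$ is the sum of the coefficients in $Z$ of the four points that the transpose of $T_3$ attaches to $x_2$. One of them is $x_1$. The other three have larger $\rho$, so they do not occur in $Z$. Hence $x_2$ occurs in $T_3Z$. It does not occur in $Z+3\langle3\rangle Z$, by maximality. This contradiction shows that $Z=0$.

Therefore $\tau x$ is a conjugate of $x$. Also $\tau x\neq x$. Otherwise an automorphism of $E$ other than $\pm1$ would act on $P$ as an odd integer $a$, and $a^2+1$ or $a^2\pm a+1$ would be divisible by $2^n$. As $\tau$ is an involution defined over $\Q$, the conjugation $x\mapsto\tau x$ is an automorphism of $\Q(x)$ of order $2$. It fixes $(E,2P)$, which is the image of both $x$ and $\tau x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main1} and Corollary \ref{cor-main}]
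Let $P\in E(K)$ have order $2^N$. For $0\leq n\leq N$, let $K_n$ be the field of definition of $(E,2^{N-n}P)\in X_1(2^n)$, and let $d_n$ be its degree. Then
$$\Q(j(E))=K_0\subseteq K_1\subseteq\cdots\subseteq K_N\subseteq K.$$
Let $k\leq N$ be the largest index with $d_k>2^{2k-12}$; the index $0$ has this property. By Theorem \ref{thm-step}, $[K_n:K_{n-1}]$ is even for $k<n\leq N$. So $2^{N-k}d_k$ divides $d$, and
$$\nu_2(d)\geq N-k,\qquad d>2^{N+k-12},\qquad d\geq2^{N-k}d_0.$$
The first two inequalities give (1), and the last two give (2). The sharpness is shown in Examples \ref{ex-cm} and \ref{ex-odd}.

The first statement of the corollary is a reformulation of (1). Under the hypotheses of the second, no subfield of $K$ has an automorphism of order $2$. Hence $k=N$ and $d>2^{2N-12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
By Theorem \ref{thm-main1}, the field $K_0=\Q(j(E))$ has degree at most $D=\lceil 2^{12}C^2\rceil$.

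Suppose that $E$ has no CM. Then $E$ is a quadratic twist of the base change of a curve $E_0/K_0$. So $E_0$ has a point of order $2^N$ with at most $2d$ conjugates over $K_0$. The group $\GL(2,\Z_2)$ acts transitively on the $3\cdot4^{N-1}$ points of order $2^N$. Theorem \ref{thm-ct} therefore gives $3\cdot4^{N-1}\leq2d\cdot B(D)$. As $d\leq C\cdot 2^N$, this fails for large $N$.

So $E$ has CM by an order $R$ of a field $F$. Since $h(R)=[K_0:\Q]\leq D$, there are finitely many possibilities for $R$. Let $c$ be its conductor. Let $T\subseteq E(K)$ be the given subgroup, and let $\mathfrak a\subseteq R$ be its annihilator. Then $\mathfrak a\cap\Z=2^N\Z$, and $\mathfrak a\subseteq2^sR$ because $T\supseteq E[2^s]$. The group $\Gal(\overline\Q/KF)$ has trivial image in $(R/\mathfrak a)^\times/R^\times$. By Theorem \ref{thm-cm},
\begin{equation}\label{eq-cm}
|(R/\mathfrak a)^\times/R^\times|\ \text{ divides }\ [KF:F(j(E))].
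\end{equation}
We have $|R^\times|\leq6$, and at least a quarter of the elements of $R/\mathfrak a$ are units. Hence $[R:\mathfrak a]\leq24d\leq 24C\cdot2^N$.

Suppose that $2$ does not split in $F$, or that $F\not\subseteq K$. Then the ideal $\mathfrak A=\mathfrak a\OO_F$, which divides $2^N$, is stable under complex conjugation. In the first case this is clear. In the second, an element of $\Gal(\overline\Q/K)$ that is non-trivial on $F$ fixes $T$, so it preserves $\mathfrak a$. Thus $2^{r+1}\OO_F\subseteq\mathfrak A\subseteq2^r\OO_F$ for some $r$. Since $c\,\mathfrak A\subseteq\mathfrak a$, the integer $2^{r+1}c$ is divisible by $2^N$. Therefore
$$[R:\mathfrak a]\geq4^r/c\geq4^{N-1}/c^3,$$
which contradicts the previous bound for large $N$.

Hence $2$ splits in $F\subseteq K$, and so $R^\times=\{\pm1\}$. Now $d=2h(R)[K:F(j(E))]$ is divisible by $h(R)\,|(R/\mathfrak a)^\times|$, by \eqref{eq-cm}. The group $(R/\mathfrak a)^\times$ contains $(\Z/2^N\Z)^\times$. The quotient surjects onto $(R/2^sR)^\times/(\Z/2^s\Z)^\times$. For $s\geq1$, this last group has order $2^{s-1}$ if $c$ is odd and $2^s$ if $c$ is even. This proves the divisibility. The final statement follows because $C$ is arbitrary.
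\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-exact}]
The degree $\varphi(2^s)\varphi(2^N)$ occurs, by Example \ref{ex-cm}. Conversely, suppose that $d\leq\varphi(2^s)\varphi(2^N)$ and $N\geq N_0(2^s)$. By Theorem \ref{thm-main2}, equality holds and $h(R)=1$. The orders of class number one in fields where $2$ splits have discriminants $-7$ and $-28$. Their $j$-invariants are $-15^3$ and $255^3$. The last statement is the case $s=0$, since $Y_1(2^N)$ is a fine moduli space for $N\geq2$.
\end{proof}

\section{Examples}\label{sec-examples}

The first two examples are standard constructions. They show that the bounds in the introduction are sharp.

\begin{example}\label{ex-cm}
Let $F=\Q(\sqrt{-7})$, write $2\OO_F=\mathfrak p\overline{\mathfrak p}$, and let $E/F$ have CM by $\OO_F$. For $N\geq2$ and $0\leq s\leq N$, put $\mathfrak a=\mathfrak p^N\overline{\mathfrak p}^{\,s}$. Then $E[\mathfrak a]\cong\Z/2^s\Z\oplus\Z/2^N\Z$. Let $K$ be the fixed field of the kernel of
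$$\Gal(\overline\Q/F)\to(\OO_F/\mathfrak a)^\times/\{\pm1\}.$$
By Theorem \ref{thm-cm}, $[K:\Q]=\varphi(2^s)\varphi(2^N)$. Over $K$, Galois acts on $E[\mathfrak a]$ through $\{\pm1\}$, so all points of $E[\mathfrak a]$ are rational on a quadratic twist of $E/K$. For $s=0$ we get $d=2^{N-1}$, and $d\cdot2^{\nu_2(d)}=2^{2N-2}$.
\end{example}

\begin{example}\label{ex-odd}
Let $N\geq3$ and $d=2^{2N-4}+1$. The genus formula shows that the genus $g$ of $X_1(2^N)$ satisfies $2g\leq2^{2N-4}$. By Riemann--Roch, there is a function over $\Q$ whose only pole is a pole of order $d$ at a rational cusp. By Hilbert's irreducibility theorem, infinitely many of its fibres are points of degree $d$. So points of order $2^N$ occur in this odd degree. In particular, the constant $2^{-12}$ in Theorem \ref{thm-main1}(1) cannot be replaced by a number larger than $2^{-4}$.
\end{example}

\begin{example}
We illustrate Section \ref{sec-proofs} for $n=4$ and $\chi(5)=i$. Here $e=2$ and $\pi=i-1$. On the vector of values $(\phi(0),\phi(1),\phi(2),\phi(3))$, formula \eqref{eq-U} gives
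$$U=\begin{pmatrix}2&i&0&-1\\0&-i&1-i&-i\\0&i&0&1\\0&i&1+i&-i\end{pmatrix},$$
with characteristic polynomial $(X-2)^2(X+1+i)^2$. The eigenvalue $\lambda_1=-1-i$ is the coefficient $a_2$ of the newform in $S_2(16,\chi)$. The $\iota$-invariant line of $V_1$ is spanned by
$$\psi=\Big(\frac{2}{3+i},\ i,\ 0,\ 1\Big).$$
Thus $v(\psi)=0$ and $v(\psi(0))=1<e$, in agreement with \eqref{eq-key2}.
\end{example}

\end{document}
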